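\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\newcommand{\DD}{\mathsf D}
\newcommand{\dd}{\mathsf d}
\newcommand{\E}{\mathbb E}
\DeclareMathOperator{\out}{out}

\title[The Davenport constant up to a logarithm]{The Davenport constant of every finite abelian group, up to a logarithm of the rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a finite abelian group with invariant factors $n_1\mid\dots\mid n_r$. We prove that its Davenport constant satisfies
\[
\sum_{j<r}(n_j-1)\ \le\ \DD(G)-n_r\ \le\ C\log(2r)\sum_{j<r}(n_j-1)
\]
with an absolute constant $C$. The left inequality is the classical bound $\DD(G)\ge\DD^*(G)$. In particular $\DD(G)/\DD^*(G)=O(\log 2r)$. The best previous general bound for this ratio was $O(r)$, and the previous general bounds for $\DD(G)$ can be quadratic in $\DD^*(G)$. We also show that the group algebra invariant $\dd(G,R)$ cannot yield such a result: for infinitely many $G$ it is at least $\DD(G)^{2-o(1)}$ for every integral domain $R$.
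\end{abstract}

\maketitle

\section{Introduction}

Let $G=C_{n_1}\oplus\dots\oplus C_{n_r}$ with $1<n_1\mid\dots\mid n_r$. A sequence over $G$ is \emph{zero-sum free} if no nonempty subsequence has sum $0$. Let $\dd(G)$ be the largest length of such a sequence. The \emph{Davenport constant} is $\DD(G)=\dd(G)+1$. If $G$ is the class group of a number field, then $\DD(G)$ is the largest number of prime ideal factors of an irreducible integer. The basic problem is to determine $\DD(G)$ in terms of $n_1,\dots,n_r$. Put
\[
\dd^*(G)=\sum_{j=1}^r(n_j-1),\qquad \DD^*(G)=\dd^*(G)+1 .
\]
Taking $n_j-1$ copies of a generator of each summand shows that $\DD(G)\ge \DD^*(G)$. Logarithms without a subscript are natural.

\subsection*{Previous results}
Olson \cite{Ol} and Kruyswijk proved that $\DD(G)=\DD^*(G)$ for $p$-groups and for $r\le2$. Equality fails in general. Gao, Geroldinger, Wang and Zeng \cite{GGWZ} recently showed that it fails even for $C_n^r$ when $n$ is not a prime power and $r$ is large, although it holds for $C_n^r$ when $r$ is fixed and $n$ is large. Wang \cite{Wa} showed that $\DD(G)-\DD^*(G)\ge m$ for $G=C_m\oplus C_{3m}^3\oplus C_{6m}$. The simplex construction in Liu \cite{Li} gives $\dd(G)\ge\frac76\dd^*(G)$ for $G=C_2^{4(k-1)}\oplus C_k$ with $k$ odd. So $\DD^*(G)$ can be wrong by a constant factor, and the question is whether it can be wrong by much more.

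The best general upper bounds known to us are the following.
\begin{align}
\DD(G)&\le n_r+n_r\log(n_1\cdots n_{r-1}),\label{old1}\\
\DD(G)&\le \tfrac{16}{5}\,r\,n_r,\label{old2}\\
\DD(G)&\le n_r+n_1\cdots n_{r-1}-1\qquad\text{if } n_r\ge n_1\cdots n_{r-1},\label{old3}\\
\DD(G)&\le n_r+(c\,r\log r)^r\,n_{r-1}\qquad\text{if } r\ge 2.\label{old4}
\end{align}
Bound \eqref{old1} is due to van Emde Boas and Kruyswijk \cite{EK}. It is an ingredient in the proof that there are infinitely many Carmichael numbers \cite{AGP}. Bound \eqref{old2} is due to Wang \cite{Wa}, and \eqref{old3} to Bhowmik and Schlage-Puchta \cite{BS}. Bound \eqref{old4}, with an absolute constant $c$, follows from the theorem of Alon and Dubiner \cite{AD} by the standard inductive method (see \cite{Gi}).

These bounds leave a large gap when the invariant factors have different sizes. For $G=C_2^{k-1}\oplus C_{2k}$ we have $\DD^*(G)=3k-1$, while the best of \eqref{old1}--\eqref{old4} has order $k^2$.

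\subsection*{New results}
Our main theorem determines $\DD(G)-\exp(G)$ within a factor $O(\log 2r)$ for every finite abelian group.

\begin{theorem}\label{T1}
For every finite abelian group $G$ with invariant factors $n_1\mid\dots\mid n_r$,
\[
n_r+\sum_{j<r}(n_j-1)\ \le\ \DD(G)\ \le\ n_r+13000\,\lceil\log_2(2r)\rceil\sum_{j<r}(n_j-1).
\]
\end{theorem}

Up to the logarithm, this replaces the product in \eqref{old3} by a sum. It gives the asymptotic formula $\DD(G)\sim\DD^*(G)$ whenever $(n_1+\dots+n_{r-1})\log(2r)=o(n_r)$, with no other restriction on the rank. We have not optimized the constant. The first step of the proof is the following bound, whose constant is small.

\begin{theorem}\label{T2}
If $G$ has rank at most $r$, where $r\ge 1$, then $\dd(G)\le\lceil2\log_2(2r)\rceil\,\dd^*(G)$.
\end{theorem}

Since the rank is at most $\dd^*(G)$, it follows that $\DD(G)=\DD^*(G)^{1+o(1)}$ as $|G|\to\infty$, uniformly over all finite abelian groups.

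Theorem \ref{T2} comes from a covering theorem. For a sequence $(g_i)_{i\in I}$ over $G$, a set $J\subseteq I$ and a subgroup $H\le G$, write
\[
\Sigma(J)=\Big\{\sum_{i\in J'}g_i: J'\subseteq J\Big\},\qquad
\out(H)=|\{i\in I: g_i\notin H\}| .
\]
The empty sum is included in $\Sigma(J)$. We say that the sequence has \emph{strength $K$ in $G$} if
\[
\out(H)\ge K\,\dd^*(G/H)\qquad\text{for every subgroup } H\le G .
\]
Here $\dd^*$ of the trivial group is $0$.

\begin{theorem}\label{T3}
Let $G$ have rank at most $r$, where $r\ge 1$, and let $(g_i)_{i\in I}$ be a sequence over $G$.
\begin{enumerate}
\item[(a)] If it has strength $2\log_2(2r)$, then $\Sigma(I)=G$.
\item[(b)] If it has strength $4\log_2(4r)$, then there is a partition $I=J_1\sqcup J_2$ with $\Sigma(J_1)=\Sigma(J_2)=G$.
\end{enumerate}
\end{theorem}

Our last result concerns the group algebra method. For an integral domain $R$, let $\dd(G,R)$ be the supremum of the lengths of sequences $g_1,\dots,g_N$ over $G$ such that
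\[
(X^{g_1}-a_1)\cdots(X^{g_N}-a_N)\ne0\ \text{ in }R[G]\qquad\text{for all }a_1,\dots,a_N\in R\setminus\{0\}.
\]
Then $\dd(G)\le\dd(G,R)$. Olson's theorem for $p$-groups and \eqref{old1} are both proved by bounding $\dd(G,R)$. Gao and Li \cite{GL} conjectured that $\dd(G,F)=\dd(G)$ for a splitting field $F$ of $G$. Smertnig \cite{Sm} disproved this by finding groups with $\dd(G,F)\ge\dd(G)+1$. We show that the loss can be nearly quadratic, however the ring is chosen.

\begin{theorem}\label{T4}
There are a constant $c>0$ and infinitely many finite abelian groups $G$ such that
\[
\dd(G,R)\ge c\,\frac{\DD(G)^2}{(\log \DD(G))^4}\qquad\text{for every integral domain }R .
\]
\end{theorem}

The exponent $2$ is best possible. Indeed, for a splitting field $F$ one has $\dd(G,F)\le n_r-1+n_r\log(|G|/n_r)$ by \cite[Theorem A]{Sm}, and this is at most $\DD(G)^2$.

We do not know whether the logarithm in Theorems \ref{T1} and \ref{T2} can be removed; see Section \ref{S7}. When $rn_r=O(\DD^*(G))$, for example for $G=C_n^r$, Wang's bound \eqref{old2} already removes it.

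\subsection*{Method}
We grow two sets of subsequence sums until their sizes add up to more than $|G|$. This strategy was used for additive bases by Alon, Linial and Meshulam \cite{ALM} and by Lev, Muzychuk and Pinchasi \cite{LMP}. Their estimates, like Lev's edge-isoperimetric inequality \cite{Le}, are in terms of the exponent. The main new tool is an isoperimetric inequality (Proposition \ref{iso}) that takes all the invariant factors into account. We apply it to the sums of a random subsequence and obtain a differential inequality. The coefficient $1$ of $n_r$ in Theorem \ref{T1} comes from a second growth argument, inside the cosets of the cyclic subgroup $n_{r-1}G$. The proofs are self-contained.

\section{Invariant factors}\label{S2}

In Sections \ref{S2}--\ref{S5} the integer $r\ge1$ is fixed, and all groups are finite abelian of rank at most $r$. For such a group $Q$ let
\[
\mathbf n(Q)=(n_1(Q),\dots,n_r(Q))
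\]
be its list of invariant factors, padded at the beginning with ones. The following interlacing property is classical.

\begin{lemma}\label{interlace}
Let $Q'$ be a subgroup of $Q$ with cyclic quotient, or a quotient of $Q$ by a cyclic subgroup. Then
\[
n_1(Q')\mid n_1(Q)\mid n_2(Q')\mid n_2(Q)\mid\dots\mid n_r(Q')\mid n_r(Q).
\]
\end{lemma}

\begin{proof}
By duality it suffices to treat the case of a subgroup. Write $Q[t]=\{x\in Q:tx=0\}$. For a prime power $p^a>1$, the number of indices $j$ with $p^a\mid n_j(Q)$ is the dimension of $Q[p^a]/Q[p^{a-1}]$ over $\mathbb F_p$. The natural map
\[
Q'[p^a]/Q'[p^{a-1}]\longrightarrow Q[p^a]/Q[p^{a-1}]
\]
is injective. Its cokernel is a quotient of $Q[p^a]/Q'[p^a]$, which embeds in the cyclic group $Q/Q'$. So the number of such indices for $Q'$ equals that for $Q$ or is one less. Hence $p^a\mid n_j(Q')$ implies $p^a\mid n_j(Q)$, and for $j<r$ the latter implies $p^a\mid n_{j+1}(Q')$.
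\end{proof}

By iteration, $n_j(Q')\mid n_j(Q)$ for every subgroup or quotient $Q'$ of $Q$.

For $a,b\in\mathbb R^r$ write $a\prec b$ if $1\le a_1\le b_1\le a_2\le b_2\le\dots\le a_r\le b_r$.

\begin{lemma}\label{numerical}
Let $(1,\dots,1)=a^0\prec a^1\prec\dots\prec a^N$ in $\mathbb R^r$, and put
\[
m_i=\prod_{j=1}^r\frac{a^i_j}{a^{i-1}_j},\qquad \Delta_i=\sum_{j=1}^r(a^i_j-a^{i-1}_j).
\]
Then $m_i-1\le\Delta_i$. Moreover, for all $\lambda_1,\dots,\lambda_N\in[0,1]$,
\[
\prod_{i=1}^N\big(1+(m_i-1)\lambda_i\big)\le\Big(1+\frac1r\sum_{i=1}^N\Delta_i\lambda_i\Big)^r .
\]
\end{lemma}

\begin{proof}
Fix $i$ and write $a=a^{i-1}$, $b=a^i$. Move a point $x$ from $a$ to $b$ by raising the first coordinate from $a_1$ to $b_1$, then the second from $a_2$ to $b_2$, and so on. Parametrize this path by $w=\prod_j x_j/a_j\in[1,m_i]$, and put $\varphi(w)=\sum_j(x_j-a_j)$. While coordinate $j$ moves, $\varphi$ is linear with slope
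\[
c_j=a_j\prod_{l<j}\frac{a_l}{b_l}.
\]
We have $c_1=a_1\ge1$ and $c_{j+1}/c_j=a_{j+1}/b_j\ge1$. So $\varphi$ is convex with all slopes at least $1$. As $\varphi(1)=0$ and $\varphi(m_i)=\Delta_i$, we get $m_i-1\le\Delta_i$ and $\varphi(1+(m_i-1)\lambda_i)\le\Delta_i\lambda_i$. Thus there is a point $x^i$, lying coordinatewise between $a^{i-1}$ and $a^i$, with
\[
\prod_j\frac{x^i_j}{a^{i-1}_j}=1+(m_i-1)\lambda_i,\qquad \sum_j(x^i_j-a^{i-1}_j)\le\Delta_i\lambda_i .
\]
Define $y^0_j=1$ and $y^i_j=y^{i-1}_jx^i_j/a^{i-1}_j$. By induction $y^i_j\le a^i_j$, and therefore
\[
y^i_j-y^{i-1}_j=\frac{y^{i-1}_j}{a^{i-1}_j}\,(x^i_j-a^{i-1}_j)\le x^i_j-a^{i-1}_j .
\]
Hence $\sum_jy^N_j\le r+\sum_i\Delta_i\lambda_i$, while $\prod_jy^N_j=\prod_i(1+(m_i-1)\lambda_i)$. The inequality of arithmetic and geometric means completes the proof.
\end{proof}

As a consequence we recover the known inequality (see \cite{GMO})
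\begin{equation}\label{super}
\dd^*(H)+\dd^*(G/H)\le\dd^*(G)\qquad(H\le G).
\end{equation}
To see it, take a chain of subgroups from $0$ through $H$ to $G$ whose successive quotients are cyclic, with orders the invariant factors of $H$ and then those of $G/H$. Now sum the inequalities $m_i-1\le\Delta_i$ along the chain.

We use the next reduction three times.

\begin{lemma}\label{minimal}
Let $W$ be a function from isomorphism classes of groups of rank at most $r$ to the nonnegative integers. Suppose that $G$ has the least order among groups with $\dd(G)>W(G)$. Then there is a zero-sum free sequence $(g_i)_{i\in I}$ over $G$ such that $|I|=W(G)$, $\Sigma(I)\ne G$, and
\[
\out(H)\ge W(G)-W(H)\qquad\text{for every } H\le G .
\]
\end{lemma}

\begin{proof}
Take a zero-sum free sequence of length $W(G)+1$ and remove one term $g$. The remaining terms satisfy $-g\notin\Sigma(I)$. A proper subgroup $H$ contains at most $\dd(H)\le W(H)$ of them.
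\end{proof}

\section{An isoperimetric inequality}

For a nonempty set $A\subseteq G$ and $g\in G$ put
\[
\delta(A)=\log\frac{|G|}{|A|},\qquad \partial_A(g)=|(A+g)\setminus A|,\qquad \lambda_A(g)=\frac{\partial_A(g)}{|A|}\in[0,1].
\]
For a given sequence $(g_i)_{i\in I}$ put
\[
\Lambda(A)=\sum_{i\in I}\lambda_A(g_i).
\]

The next lemma can be deduced from Ruzsa's version of Pl\"unnecke's inequality for different summands \cite{Ru}. We give a direct proof.

\begin{lemma}\label{chain}
Let $g_1,\dots,g_N$ generate $G$. Put $H_i=\langle g_1,\dots,g_i\rangle$ and $m_i=[H_i:H_{i-1}]$, where $H_0=0$. For every nonempty $A\subseteq G$,
\[
\delta(A)\le\sum_{i=1}^N\log\big(1+(m_i-1)\lambda_A(g_i)\big).
\]
\end{lemma}

\begin{proof}
We use induction on $N$, the case $N=0$ being trivial. Put $H=H_1$ and $m=m_1=|H|$. For a coset $y\in G/H$ let $a(y)=|A\cap y|$. For $t=1,\dots,m$ let
\[
A_t=\{y\in G/H:a(y)\ge t\},\qquad p_t=|A_t|/|A| .
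\]
Then $p_1\ge\dots\ge p_m$ and $\sum_tp_t=1$. Since $g_1$ generates $H$, every coset with $0<a(y)<m$ contains a point of $(A+g_1)\setminus A$. Hence $p_1-p_m\le\lambda_A(g_1)$, and
\begin{equation}\label{first}
mp_1=1+\sum_{t=2}^m(p_1-p_t)\le1+(m-1)\lambda_A(g_1).
\end{equation}
For $g\in G$ with image $\bar g\in G/H$ we have
\[
\partial_A(g)\ge\sum_{y\in G/H}\max\{a(y-\bar g)-a(y),0\}=\sum_{t=1}^m|(A_t+\bar g)\setminus A_t| .
\]
Dividing by $|A|$ gives
\begin{equation}\label{levels}
\sum_{t:\,p_t>0}p_t\,\lambda_{A_t}(\bar g)\le\lambda_A(g).
\end{equation}
If $p_t>0$, then $|G|/|A|=mp_t\,|G/H|/|A_t|$. The induction hypothesis in $G/H$ therefore gives
\[
\delta(A)\le\log(mp_1)+\sum_{i=2}^N\log\big(1+(m_i-1)\lambda_{A_t}(\bar g_i)\big).
\]
Average this over $t$ with weights $p_t$. The lemma follows from \eqref{first}, \eqref{levels} and the concavity of the logarithm.
\end{proof}

We apply Lemma \ref{chain} with the terms in a particular order, as in the greedy algorithm for matroids. Suppose that the sequence generates $G$, and fix $A$. Number the terms $g_1,\dots,g_N$ so that the numbers $\lambda_i=\lambda_A(g_i)$ are nondecreasing, and define $H_i$ and $m_i$ as above. We call this the \emph{sorted chain} of $A$. Since $\out(H_{i-1})\le N-i+1$, we have
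\begin{equation}\label{single}
\out(H_{i-1})\,\lambda_i\le\Lambda(A).
\end{equation}
Let $\Phi$ be a real function on the subgroups of $G$ with $\Phi(G)=0$ and $\Phi(H)\le\out(H)$ for all $H$. With $\lambda_0=0$, summation by parts gives
\begin{equation}\label{abel}
\begin{split}
\sum_{i=1}^N\big(\Phi(H_{i-1})-\Phi(H_i)\big)\lambda_i
&=\sum_{i=1}^N\Phi(H_{i-1})(\lambda_i-\lambda_{i-1})\\
&\le\sum_{i=1}^N(N-i+1)(\lambda_i-\lambda_{i-1})=\Lambda(A).
\end{split}
\end{equation}

\begin{proposition}\label{iso}
If the sequence has strength $K>0$ in $G$, then every nonempty $A\subseteq G$ satisfies
\[
\frac{|G|}{|A|}\le\Big(1+\frac{\Lambda(A)}{Kr}\Big)^r .
\]
\end{proposition}

\begin{proof}
The sequence generates $G$, because $\out(H)>0$ for every proper subgroup $H$. Take the sorted chain of $A$. By Lemma \ref{interlace},
\[
(1,\dots,1)=\mathbf n(G/H_N)\prec\mathbf n(G/H_{N-1})\prec\dots\prec\mathbf n(G/H_0).
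\]
In the step from $G/H_i$ to $G/H_{i-1}$ the product of the coordinates is multiplied by $m_i$. Their sum increases by $\Delta_i=\dd^*(G/H_{i-1})-\dd^*(G/H_i)$. Lemmas \ref{chain} and \ref{numerical} give
\[
\frac{|G|}{|A|}\le\Big(1+\frac1r\sum_i\Delta_i\lambda_i\Big)^r .
\]
By \eqref{abel} with $\Phi(H)=K\dd^*(G/H)$, we have $\sum_i\Delta_i\lambda_i\le\Lambda(A)/K$.
\end{proof}

\section{Random subsequences: proofs of Theorems \ref{T2} and \ref{T3}}

For $t\in[0,1]$ let $I_t$ be the random subset of $I$ that contains each index independently with probability $t$. For any real function $f$ on the subsets of $I$, differentiating the polynomial $\E f(I_t)$ gives the Margulis--Russo formula
\begin{equation}\label{russo}
\frac{d}{dt}\,\E f(I_t)=\sum_{i\in I}\E\big[f(I_t\cup\{i\})-f(I_t\setminus\{i\})\big].
\end{equation}

We need two elementary facts. First, if $A'=A\cup(A+g)$, then $(A'+g)\setminus A'$ is contained in $(A+2g)\setminus(A+g)$. Hence
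\begin{equation}\label{diminish}
\partial_{A'}(g)\le\partial_A(g)\qquad\text{and}\qquad\lambda_{A'}(g)\le\lambda_A(g).
\end{equation}
Second,
\begin{equation}\label{pigeon}
\delta(A)+\delta(B)<\log4\quad\Longrightarrow\quad A+B=G .
\end{equation}
Indeed, the hypothesis gives $|A|+|B|\ge2\sqrt{|A||B|}>|G|$, so $A$ meets $x-B$ for every $x\in G$.

\begin{lemma}\label{growth}
Let $\Psi$ be a concave increasing bijection of $[0,\infty)$ that is continuously differentiable on $(0,\infty)$. Suppose that $\delta(A)\le\Psi(\Lambda(A))$ for every nonempty $A\subseteq G$. If $v>0$ and $p\in(0,1]$ satisfy
\[
\int_v^\infty\frac{\Psi'(x)}{x}\,dx\le p\log2,
\]
then $\E\,\delta(\Sigma(I_p))<\Psi(v)$.
\end{lemma}

\begin{proof}
Put $s(t)=\E\,\delta(\Sigma(I_t))$. Adding a new term $g$ changes a set of sums $A$ into $A\cup(A+g)$, which has size $(1+\lambda_A(g))|A|$. So \eqref{russo} gives
\[
-s'(t)=\sum_{i\in I}\E\log\big(1+\lambda_{\Sigma(I_t\setminus\{i\})}(g_i)\big).
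\]
By \eqref{diminish}, $\lambda_{\Sigma(I_t\setminus\{i\})}(g_i)\ge\lambda_{\Sigma(I_t)}(g_i)$. Also $\log(1+\lambda)\ge\lambda\log2$ for $\lambda\in[0,1]$. Using Jensen's inequality for the convex function $\Psi^{-1}$, we obtain
\[
-s'(t)\ge(\log2)\,\E\,\Lambda(\Sigma(I_t))\ge(\log2)\,\Psi^{-1}(s(t)).
\]
Suppose that $s(p)\ge\Psi(v)$. Then $s(t)\ge\Psi(v)>0$ on $[0,p]$. Since $s(0)=\log|G|$ is finite,
\[
p\log2\le\int_0^p\frac{-s'(t)\,dt}{\Psi^{-1}(s(t))}
=\int_{s(p)}^{s(0)}\frac{dy}{\Psi^{-1}(y)}
<\int_{\Psi(v)}^\infty\frac{dy}{\Psi^{-1}(y)}
=\int_v^\infty\frac{\Psi'(x)}{x}\,dx .
\]
This contradicts the hypothesis.
\end{proof}

For $K>0$ put $\Psi_K(x)=r\log(1+x/(Kr))$. Then
\begin{equation}\label{integral}
\Psi_K(v)\le\frac vK,\qquad\int_v^\infty\frac{\Psi_K'(x)}{x}\,dx=\frac1K\log\Big(1+\frac{Kr}{v}\Big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $q=2$ in case (a) and $q=4$ in case (b). The sequence has strength $K=q\log_2(qr)$, so $\delta(A)\le\Psi_K(\Lambda(A))$ by Proposition \ref{iso}. Take $v=Kr/(qr-1)$. The integral in \eqref{integral} equals $(\log 2)/q$. By Lemma \ref{growth} and Bernoulli's inequality,
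\[
\E\,\delta(\Sigma(I_{1/q}))<\Psi_K(v)=-r\log\Big(1-\frac1{qr}\Big)\le-\log\Big(1-\frac1q\Big).
\]
Assign each index independently and uniformly to one of $q$ classes. Each class is distributed as $I_{1/q}$. Hence some partition $I=T_1\sqcup\dots\sqcup T_q$ satisfies
\[
\sum_{l=1}^q\delta(\Sigma(T_l))<-q\log\Big(1-\frac1q\Big)\le\log4 .
\]
All the summands are nonnegative. By \eqref{pigeon}, $\Sigma(T_l\cup T_{l'})=G$ whenever $l\ne l'$. This proves both statements.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $K=\lceil2\log_2(2r)\rceil$. If the theorem fails, apply Lemma \ref{minimal} with $W=K\dd^*$. By \eqref{super}, the resulting sequence satisfies
\[
\out(H)\ge K\big(\dd^*(G)-\dd^*(H)\big)\ge K\dd^*(G/H)
\]
for all $H\le G$. Theorem \ref{T3}(a) gives $\Sigma(I)=G$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{T1}}\label{S5}

The lower bound in Theorem \ref{T1} is $\DD(G)\ge\DD^*(G)$. Since $\DD(C_n)=n$, we may assume that $r\ge2$. Put
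\[
L=\lceil\log_2(2r)\rceil,\qquad e(H)=n_r(H),\qquad b(H)=\sum_{j<r}\big(n_j(H)-1\big).
\]
Thus $e(H)$ is the exponent of $H$, and $\dd^*(H)=e(H)-1+b(H)$. If $H$ is a proper subgroup of $G$, then $e(H)\mid e(G)$ and $b(H)\le b(G)$, and $(e(H),b(H))\ne(e(G),b(G))$.

We first remove the logarithm from the largest invariant factor.

\begin{proposition}\label{crude}
Every group $G$ of rank at most $r$ satisfies $\dd(G)\le200\big(e(G)-1+L\,b(G)\big)$.
\end{proposition}

\begin{proof}
Suppose not, and apply Lemma \ref{minimal} with $W=200(e-1+Lb)$. Write $n=e(G)$. We obtain a sequence with $\Sigma(I)\ne G$ and
\[
\out(H)\ge\Phi(H):=200\big(n-e(H)\big)+200L\big(b(G)-b(H)\big)\qquad(H\le G).
\]
In particular the sequence generates $G$. Fix a nonempty $A\subseteq G$ and take its sorted chain. Put
\[
e_i=e(H_i),\qquad m_i'=\prod_{j<r}\frac{n_j(H_i)}{n_j(H_{i-1})},\qquad z_i=(m_i-m_i')\lambda_i .
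\]
Then $m_i=m_i'e_i/e_{i-1}$, so $z_i\ge0$, and
\begin{equation}\label{split}
1+(m_i-1)\lambda_i\le\big(1+(m_i'-1)\lambda_i\big)(1+z_i).
\end{equation}

By \eqref{abel}, $\sum_i(b(H_i)-b(H_{i-1}))\lambda_i\le\Lambda(A)/(200L)$. By Lemma \ref{interlace} we may apply Lemma \ref{numerical}, in dimension $r-1$, to the first $r-1$ coordinates of the vectors $\mathbf n(H_i)$. Since $(1+x/(r-1))^{r-1}\le(1+x/r)^r$ for $x\ge 0$, this gives
\begin{equation}\label{lowpart}
\sum_i\log\big(1+(m_i'-1)\lambda_i\big)\le\Psi_{200L}(\Lambda(A)).
\end{equation}

Now let $i$ be an index with $z_i>0$. Then $e_{i-1}$ is a proper divisor of $e_i$, so $e_{i-1}\le e_i/2\le n/2$. Hence $\out(H_{i-1})\ge100n$, and \eqref{single} gives $\lambda_i\le\Lambda(A)/(100n)$. Also $m_i\le e_i$, because $H_i/H_{i-1}$ is cyclic. So $z_i\le e_i\Lambda(A)/(100n)$. Along these indices the numbers $e_i$ at least double, and they never exceed $n$. Using $\log(1+z)\le\sqrt z$, we get
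\begin{equation}\label{toppart}
\sum_i\log(1+z_i)\le\frac{\sqrt{\Lambda(A)}}{10}\sum_{k\ge0}2^{-k/2}\le0.35\sqrt{\Lambda(A)} .
\end{equation}

By Lemma \ref{chain} and \eqref{split}--\eqref{toppart}, we have $\delta(A)\le\Psi(\Lambda(A))$ with
\[
\Psi(x)=0.35\sqrt x+\Psi_{200L}(x).
\]
By \eqref{integral}, $\Psi(2)<0.51<\log2$. Since $\log(1+100Lr)\le5+2L\le7L$, we also have
\[
\int_2^\infty\frac{\Psi'(x)}{x}\,dx=\frac{0.35}{\sqrt2}+\frac{\log(1+100Lr)}{200L}<0.29<\frac{\log2}{2}.
\]
Lemma \ref{growth} gives $\E\,\delta(\Sigma(I_{1/2}))<\log2$. The complement of $I_{1/2}$ has the same distribution as $I_{1/2}$. So some $J\subseteq I$ satisfies $\delta(\Sigma(J))+\delta(\Sigma(I\setminus J))<\log4$. By \eqref{pigeon}, $\Sigma(I)=G$, a contradiction.
\end{proof}

Next we show that the two covering subsequences in Theorem \ref{T3}(b) can be chosen short.

\begin{lemma}\label{short}
If a sequence $(g_i)_{i\in I}$ has strength $8L$ in a group $Q$, then there are disjoint sets $J_1,J_2\subseteq I$ with $\Sigma(J_1)=\Sigma(J_2)=Q$ and $|J_1|+|J_2|\le8L\,\dd^*(Q)$.
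\end{lemma}

\begin{proof}
We use induction on $|Q|$. For $Q=0$ take both sets empty. Otherwise there are at least $8L\,\dd^*(Q)$ nonzero terms. Let $V$ be minimal among the nonzero subgroups that contain at least $8L\,\dd^*(V)$ nonzero terms, and select exactly $8L\,\dd^*(V)$ such terms.

Every proper subgroup $V'$ of $V$, including $V'=0$, contains at most $8L\,\dd^*(V')$ selected terms. By \eqref{super}, the selected terms have strength $8L$ in $V$. As $8L\ge4\log_2(4r)$, Theorem \ref{T3}(b) splits them into two parts, each with set of sums $V$.

The selected terms lie in $V$, so the images of the other terms have strength $8L$ in $Q/V$. By induction they contain two disjoint subsequences, of total length at most $8L\,\dd^*(Q/V)$, each with set of sums $Q/V$. Join one of these to each of the two parts. Both resulting subsequences have set of sums $Q$, and their total length is at most $8L\,\dd^*(Q)$ by \eqref{super}.
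\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
We must show that $\dd(G)\le W(G)$, where $W=e-1+13000Lb$. Suppose not, and take $G$ and $(g_i)_{i\in I}$ from Lemma \ref{minimal}. Write $n=e(G)$, $b=b(G)$ and $\ell=n_{r-1}(G)$. The sequence is zero-sum free, $|I|=n-1+13000Lb$, $\Sigma(I)\ne G$, and
\begin{equation}\label{outW}
\out(H)\ge\big(n-e(H)\big)+13000L\big(b-b(H)\big)\qquad(H\le G).
\end{equation}
The group $G$ is not cyclic, so $b\ge1$ and $\ell\le b+1\le2b$. Proposition \ref{crude} gives $13000Lb\le200(n+Lb)$, that is,
\begin{equation}\label{nlarge}
n\ge64Lb .
\end{equation}
Put $Z=\ell G$ and $U=\{x\in G:\ell x=0\}$. The group $Z$ is cyclic of order $n/\ell$. Both $G/Z$ and $U$ have invariant factors $n_1(G),\dots,n_{r-1}(G),\ell$. Hence
\[
\dd^*(G/Z)=\dd^*(U)=b+\ell-1\le2b .
\]

\emph{Step 1: two short subsequences cover $G/Z$.}
Let $Z\le H\le G$. If $e(H)=n$, then \eqref{super} gives
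\[
b-b(H)=\dd^*(G)-\dd^*(H)\ge\dd^*(G/H).
\]
If $e(H)<n$, then
\[
n-e(H)\ge n/2\ge16Lb\ge8L\,\dd^*(G/H).
\]
In both cases \eqref{outW} gives $\out(H)\ge8L\,\dd^*(G/H)$. So the image of the sequence has strength $8L$ in $G/Z$. By Lemma \ref{short} there are disjoint $J_1,J_2\subseteq I$ with
\[
\Sigma(J_1)+Z=\Sigma(J_2)+Z=G,\qquad|J_1|+|J_2|\le16Lb\le n/4 .
\]
Let $I'=I\setminus(J_1\cup J_2)$.

\emph{Step 2: counting the remaining terms.}
For a subgroup $P$ of $Z$ let $N(P)$ be the number of $i\in I'$ with $\ell g_i\notin P$. We claim that
\begin{equation}\label{count}
|P|\,N(P)\ge n\qquad\text{for every proper subgroup $P$ of $Z$.}
\end{equation}
By Theorem \ref{T2}, at most $\dd(U)\le4Lb$ terms lie in $U$. So $N(0)\ge|I|-20Lb\ge n$, which proves the claim for $P=0$.

Let $P\ne0$. The subgroup $H=\{x\in G:\ell x\in P\}$ has exponent at most $\ell|P|$, and $\ell|P|\le n/2$. By \eqref{outW},
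\[
N(P)\ge n-\ell|P|-n/4\ge n/4 .
\]
This proves the claim if $|P|\ge4$. If $|P|\in\{2,3\}$, then $\ell|P|\le6b\le n/4$ by \eqref{nlarge}. In that case $N(P)\ge n/2$, and the claim holds again.

\emph{Step 3: a lower bound for the boundary.}
Let $J\subseteq I'$ and $A=\Sigma(J_1\cup J)$. We claim that
\begin{equation}\label{boundary}
\sum_{i\in I'}\partial_A(g_i)\ge|G| .
\end{equation}
The set $A$ meets every coset of $Z$, since it contains $\Sigma(J_1)$. It contains no whole coset of $Z$, since otherwise $\Sigma(I)\supseteq A+\Sigma(J_2)=G$. So for each coset $y$ of $Z$, the stabilizer
\[
P_y=\{x\in Z:(A\cap y)+x=A\cap y\}
\]
is a proper subgroup of $Z$. For $x\in Z\setminus P_y$, the set $((A\cap y)+x)\setminus A$ is a nonempty union of cosets of $P_y$ inside $y$. As $\ell g_i\in Z$ for every $i$, \eqref{count} gives
\[
\sum_{i\in I'}\partial_A(\ell g_i)\ge\sum_{y\in G/Z}|P_y|\,N(P_y)\ge n\,|G/Z|=\ell\,|G| .
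\]
We always have $\partial_A(x+x')\le\partial_A(x)+\partial_A(x')$, and hence $\partial_A(\ell g_i)\le\ell\,\partial_A(g_i)$. This proves \eqref{boundary}.

\emph{Step 4: conclusion.}
Let $I'_t$ contain each element of $I'$ independently with probability $t$, and put $f(t)=\E\,|\Sigma(J_1\cup I'_t)|$. By \eqref{russo}, \eqref{diminish} and \eqref{boundary},
\[
f'(t)=\sum_{i\in I'}\E\,\partial_{\Sigma(J_1\cup(I'_t\setminus\{i\}))}(g_i)\ \ge\ \E\sum_{i\in I'}\partial_{\Sigma(J_1\cup I'_t)}(g_i)\ \ge\ |G| .
\]
So $f(1)\ge f(0)+|G|>|G|$. This is impossible, because $f(1)$ is the size of a subset of $G$.
\end{proof}

\section{Group algebras: proof of Theorem \ref{T4}}

Let $y$ be large and let $k$ be the product of the odd primes up to $y$. By Chebyshev's estimate, $y=O(\log k)$. Put
\[
G=C_2^k\oplus C_k\cong C_2^{k-1}\oplus C_{2k}.
\]
By Theorem \ref{T2}, $3k-1\le\DD(G)=O(k\log k)$. It therefore suffices to show that $\dd(G,R)\ge c'k^2/(\log k)^2$ for every integral domain $R$, with an absolute constant $c'>0$.

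Let $F$ be an algebraic closure of the fraction field of $R$. If $F$ has characteristic $p>0$ and $p\mid k$, put $m=k/p$. Otherwise put $m=k$. Then $m\ge k/y$, and $F$ contains $m$ distinct $m$th roots of unity. Put
\[
w=\Big\lfloor\frac{k}{2\log_2k}\Big\rfloor,\qquad N=mw .
\]
Then $N\ge c'k^2/(\log k)^2$. Also $N\le k^2$, so $N^w\le2^k$.

Choose $v_1,\dots,v_N\in C_2^k$ such that any $w$ of them are linearly independent over $\mathbb F_2$. This can be done greedily, as in the Gilbert--Varshamov bound: at each step at most $N^{w-1}<2^k$ vectors are sums of at most $w-1$ earlier ones. Let $h\in C_k$ have order $m$, and put $g_i=(v_i,h)$.

Let $a_1,\dots,a_N\in R\setminus\{0\}$. Since $m$ is odd, the squares of the $m$th roots of unity are distinct. So there is an $m$th root of unity $\zeta$ for which the set $J=\{i:a_i^2=\zeta^2\}$ has at most $N/m=w$ elements. Consider the algebra homomorphism
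\[
F[C_2^k\oplus\langle h\rangle]\longrightarrow F[C_2^k],\qquad X^{(v,jh)}\longmapsto\zeta^jX^v .
\]
It sends $\prod_i(X^{g_i}-a_i)$ to $\prod_i(\zeta X^{v_i}-a_i)$. For $i\notin J$ the factor $\zeta X^{v_i}-a_i$ is a unit, because
\[
(\zeta X^{v_i}-a_i)(\zeta X^{v_i}+a_i)=\zeta^2-a_i^2\ne0 .
\]
The vectors $v_i$ with $i\in J$ are linearly independent. So the coefficient of $X^0$ in $\prod_{i\in J}(\zeta X^{v_i}-a_i)$ is $\prod_{i\in J}(-a_i)\ne0$. The image of the product is thus a unit times a nonzero element. Hence $\prod_i(X^{g_i}-a_i)\ne0$ in $R[G]$, and $\dd(G,R)\ge N$. \qed

\section{The remaining logarithm}\label{S7}

It is natural to conjecture that Theorem \ref{T1} holds with an absolute constant in place of $13000\lceil\log_2(2r)\rceil$, so that $\DD(G)=O(\DD^*(G))$ for all $G$. The examples of Wang and Liu quoted in the introduction show that such a constant must exceed $1$.

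Uniform random splitting cannot remove the logarithm. The sequence consisting of $K$ copies of a basis of $C_2^r$ has strength $K$, but a random half of it generates the group only with probability $(1-2^{-K})^r$. Moreover, a union of $K(p-1)$ bases of $\mathbb F_p^r$ has strength $K$. So Theorem \ref{T3}(a) with a constant strength would imply the additive basis conjecture of Jaeger, Linial, Payan and Tarsi \cite{JLPT}.

\begin{thebibliography}{99}

\bibitem{AGP} W. R. Alford, A. Granville and C. Pomerance, \emph{There are infinitely many Carmichael numbers}, Ann. of Math. 139 (1994), 703--722.

\bibitem{AD} N. Alon and M. Dubiner, \emph{A lattice point problem and additive number theory}, Combinatorica 15 (1995), 301--309.

\bibitem{ALM} N. Alon, N. Linial and R. Meshulam, \emph{Additive bases of vector spaces over prime fields}, J. Combin. Theory Ser. A 57 (1991), 203--210.

\bibitem{BS} G. Bhowmik and J.-C. Schlage-Puchta, \emph{Davenport's constant for groups with large exponent}, arXiv:1702.03403.

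\bibitem{EK} P. van Emde Boas and D. Kruyswijk, \emph{A combinatorial problem on finite abelian groups III}, Report ZW-1969-008, Math. Centrum, Amsterdam, 1969.

\bibitem{GGWZ} W. Gao, A. Geroldinger, G. Wang and X. Zeng, \emph{A disproof of the van Emde Boas--Kruyswijk conjecture on the Davenport constant}, arXiv:2611.24775.

\bibitem{GL} W. Gao and Y. Li, \emph{Remarks on group rings and the Davenport constant}, Ars Combin. 101 (2011), 417--423.

\bibitem{Gi} B. Girard, \emph{An asymptotically tight bound for the Davenport constant}, arXiv:1709.08033.

\bibitem{GMO} D. J. Grynkiewicz, L. E. Marchan and O. Ordaz, \emph{Representation of finite abelian group elements by subsequence sums}, J. Th\'eor. Nombres Bordeaux 21 (2009), 559--587.

\bibitem{JLPT} F. Jaeger, N. Linial, C. Payan and M. Tarsi, \emph{Group connectivity of graphs---a nonhomogeneous analogue of nowhere-zero flow properties}, J. Combin. Theory Ser. B 56 (1992), 165--182.

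\bibitem{Le} V. F. Lev, \emph{Edge-isoperimetric problem for Cayley graphs and generalized Takagi function}, arXiv:1202.2566.

\bibitem{LMP} V. F. Lev, M. E. Muzychuk and R. Pinchasi, \emph{Additive bases in abelian groups}, arXiv:0812.2613.

\bibitem{Li} C. Liu, \emph{Davenport constants with growing binary rank}, arXiv:2610.38447.

\bibitem{Ol} J. E. Olson, \emph{A combinatorial problem on finite abelian groups I, II}, J. Number Theory 1 (1969), 8--10 and 195--199.

\bibitem{Ru} I. Z. Ruzsa, \emph{An application of graph theory to additive number theory}, Scientia Ser. A 3 (1989), 97--109.

\bibitem{Sm} D. Smertnig, \emph{On the Davenport constant and group algebras}, arXiv:0907.4913.

\bibitem{Wa} G. Wang, \emph{Disproving conjectures on the Davenport and Narkiewicz constants}, arXiv:2609.29878.

\end{thebibliography}

\end{document}
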